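\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cross}{\mathrm{Cross}}
\newcommand{\Nod}{\mathrm{Nod}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Fields rougher than the Gaussian Free Field\\ do not determine their nodal lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be the planar fractional Gaussian field of order $s\in(0,1)$, a family that interpolates between white noise and the Gaussian Free Field. Let $f_\eps$ be a mollification of $h$ at scale $\eps$. We prove that the event that a level line of $f_\eps$ crosses a given quadrilateral stays, as $\eps\to0$, at a positive distance from every event of $h$. Hence the level lines converge in probability along no subsequence, and none of their scaling limits is a function of the field. The same holds for the cut-off sums $\sum_{0<\lambda_n\leq L}\xi_n\lambda_n^{-s/2}\psi_n$ of eigenfunctions on a flat torus when $1/2<s<1$. The obstruction comes from macroscopic pivotal points, which we construct by means of a separation estimate for interfaces that needs no Markov property.
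\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting and main results}

Let $\Sigma$ be a closed surface, $(\lambda_n,\psi_n)$ the eigenvalues and normalized eigenfunctions of its laplacian, and $(\xi_n)$ independent standard gaussians. For $s\geq0$, consider
\begin{equation}\label{sum}
f_L=\sum_{0<\lambda_n\leq L}\xi_n\lambda_n^{-s/2}\psi_n .
\end{equation}
The value $s=0$ gives the usual cut-off ensemble, and $s=1$ gives the cut-off Gaussian Free Field studied by Rivera \cite{riv}. For each $s$, the sums converge almost surely to a random distribution $h$, \textbf{the fractional Gaussian field} of order $s$. Do their nodal lines converge as well?

When $s>1$, the field $h$ is continuous and has level sets in the usual sense. When $s=1$ it is no longer a function. Nevertheless, Schramm and Sheffield \cite{ss09,ss13} proved that the chordal zero line of its piecewise linear approximations converges in probability to an SLE$_4$ curve determined by $h$. In the open questions of their survey \cite{lssw}, Lodhia, Sheffield, Sun and Watson ask when the level sets of a mollified fractional field converge, and whether this theorem has an analogue for other orders. We show that in the plane \textbf{it has no analogue for any $s\in(0,1)$}.

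Let $h$ be the stationary centered gaussian distribution on $\R^2$ with spectral density $|\xi|^{-2s}$. Its covariance is a multiple of $|x-y|^{-2(1-s)}$. We set $f_\eps=m_\eps*h$ with $m_\eps=\eps^{-2}m(\cdot/\eps)$, in one of two cases.
\begin{itemize}
\item[(A)] $0<s<1$ and $m$ is a non-negative radial Schwartz function with integral one, such as a bump function or the heat kernel.
\item[(B)] $1/2<s<1$ and $\hat m$ is the indicator of the unit disk. This is the planar version of \eqref{sum}.
\end{itemize}
A \textbf{quad} $Q$ is the image of a closed square by a diffeomorphism, with its left, top, right and bottom sides. For $\ell\in\R$, let $\Cross_\eps$ (resp.\ $\Nod_\eps$) be the event that a component of $Q\cap\{f_\eps\geq\ell\}$ (resp.\ of $Q\cap\{f_\eps=\ell\}$) meets the left and right sides.

\begin{thm}\label{main}
Assume (A) or (B). For each quad $Q$ and each $\ell\in\R$, there is $c>0$ such that for every event $A$ measurable with respect to $h$,
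\[ \liminf_{\eps\to0}\prob(A\,\triangle\,\Cross_\eps)\geq c\qquad\text{and}\qquad\liminf_{\eps\to0}\prob(A\,\triangle\,\Nod_\eps)\geq c. \]
\end{thm}

Each $\Cross_\eps$ is itself an event of $h$. So however small $\eps$ is, refining the cut-off further changes the crossing with probability about $c$ or more. In particular, $\one_{\Cross_\eps}$ and $\one_{\Nod_\eps}$ converge in probability along no subsequence. Neither does $\{f_\eps\geq\ell\}$ in the quad-crossing space of \cite{ssm}, since in a strictly monotone family of quads all but countably many are continuity points for a given limit. Moreover, if $(h,I)$ is any subsequential limit in law of $(h,\one_{\Cross_\eps})$, then $I$ is not a function of $h$. The result carries over to sums of eigenfunctions.

\begin{thm}\label{torus}
Let $\Sigma$ be a flat torus, $1/2<s<1$, and let $f_L$ be given by \eqref{sum}. For each quad $Q\subset\Sigma$ and each $\ell\in\R$, the conclusion of Theorem \ref{main} holds for $f_L$ as $L\to\infty$, with $A$ any event of the sequence $(\xi_n)$.
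\end{thm}

The proof shows where the extra randomness is located.

\begin{thm}\label{pivthm}
Assume (A) or (B). For each quad $Q$ and each $\ell\in\R$, there is $c>0$ with the following property. For every $r>0$ and all small enough $\eps$, with probability at least $c$, some disk of radius at most $r$ is joined in $Q$ to the left and right sides by $\{f_\eps\geq\ell\}$, and to the top and bottom sides by $\{f_\eps\leq\ell\}$.
\end{thm}

We do not treat $s=1$, curved surfaces, or the sharp cut-off with $s\leq1/2$. We also make no claim about convergence in law.

The percolation theory of nodal lines goes back to Beffara and Gayet \cite{bg}. For the Bargmann--Fock field, whose correlations decay fast, Garban and Vanneuville \cite{gv} proved that crossing events are noise sensitive, as they are in independent percolation \cite{bks}. The fields considered here have non-integrable correlations. For $s>1/4$ they are predicted to leave the universality class of independent percolation \cite{wei,jgrs}, with crossings that remain correlated with the macroscopic field. Theorem \ref{main} says that this correlation is never perfect, even for $s$ arbitrarily close to $1$. The closest rigorous work is that of Muirhead \cite{mui}, who proved sharpness of the phase transition and box-crossing estimates for such strongly correlated fields.

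Section \ref{sec_sep} contains crossing estimates and the separation of interfaces. In Section \ref{sec_tree} we construct pivotal points for a class of layered fields. Section \ref{sec_cov} compares $f_\eps$ with such a field and proves Theorems \ref{main} and \ref{pivthm}. Section \ref{sec_torus} deals with the torus. Three classical inequalities are gathered in the appendix.

\subsection{Comparison with independent percolation}

Put $a=1-s$. The part of $h$ living at scale $t$ has amplitude $t^{-a}$. A unit change of level therefore has only a chance of order $t^a$ to affect a given box of side $t$. If it is to affect a macroscopic crossing, about $t^{-a}$ such boxes must be pivotal. This number diverges exactly when $s<1$, so one expects the pivotal boxes to form a supercritical branching process.

We make this rigorous by building \textbf{a tree of pivotal cells} whose weighted population is bounded in $L^2$. An event of $h$ hardly depends on the noise inside a leaf, whereas the crossing does, and Theorem \ref{main} follows. The use of a second moment of pivotals is borrowed from Garban, Pete and Schramm \cite{gps}. The question itself is a planar relative of the endogeny problem of \cite{ab}.

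To attach a cell to its parent, we need to know that interfaces are well separated. For independent percolation this is due to Kesten \cite{kes}; see \cite{gmm} for a recent general treatment. Our fields are dependent at all scales, and we have neither a Markov property nor a BK inequality. We use instead \textbf{a cutting argument}. Two interfaces that run side by side can be cut off at many different depths, and the depth can be read from the result, so this situation is rare. Finally, to count pivotal boxes when $s$ is small, we apply the OSSS inequality to a multiscale decomposition, as in \cite{mui}.

\begin{center}
\begin{tabular}{|p{3.3cm}|p{4.3cm}|p{5.2cm}|}
\hline
\textbf{Step} & \textbf{Independent case} & \textbf{Fractional field}\\ \hline
Arm estimates & RSW, independence & general RSW theorem, calm scales\\ \hline
Separation & exploration, BK & cutting argument\\ \hline
First moment & five-arm exponent & shift of the level, OSSS\\ \hline
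Second moment & quasi-multiplicativity & normalized tree of cells\\ \hline
\end{tabular}
\end{center}

\subsection{The layered field}\label{sec_def}

We write $D(x,r)$ for disks and $A(x;u,v)$ for closed rings. Let $q\geq0$ be smooth, radial and supported in the unit disk, and let $q_t=t^{-2}q(\cdot/t)$. Let $W$ be a white noise on $\R^2\times(0,\infty)$ with intensity $dw\,dt/t$. We call $w$ the position and $t$ the scale. For an interval $I$, set
\[ h_I(x)=\int_{\R^2\times I}t^s q_t(x-w)\,W(dw,dt). \]
Its spectral density is $\varrho_I(\xi)=\int_I t^{2s-1}\hat q(t\xi)^2dt$. After multiplying $q$ by a constant, we may take $h=h_{(0,\infty)}$. The layer $h_{(t/2,t]}$ is smooth and has the law of $t^{-a}h_{(1/2,1]}(\cdot/t)$. We will use two consequences, valid for each fixed $K$.
\begin{itemize}
\item[(L1)] The variables $t^a\sup_{D(x,Kt)}|h_{(t,t']}|$, $t<t'\leq\infty$, have uniformly gaussian tails. This follows from Fernique's theorem by summing over dyadic layers, since $a>0$.
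\item[(L2)] Adding the constant $\lambda t^{-a}$ to $h_{(t/2,t]}$ on $D(x,Kt)$ changes its law there by a density with second moment at most $e^{C_K\lambda^2}$. This is the Cameron--Martin formula for a constant shift of $W$ on $D(x,(K+1)t)\times(t/2,t]$.
\end{itemize}

Fix $\gamma\geq4$ and let $b>0$ be small. A \textbf{microscopic field} is a $C^1$ field of the form $g(x)=\int_{\R^2\times(0,b]}k_t(x-w)W(dw,dt)$ such that the $k_t$ are radial and supported in $D(0,b)$, the covariance of $g$ is non-negative, and $\E\sup_{D(0,1)}|\nabla g|\leq b^{1-\gamma}$. We set
\[ \phi_t=g+h_{(b,t]},\qquad b\leq t\leq\infty. \]
Thus $\phi_t$ is isotropic, has non-negative covariance, and $\phi_t(x)$ only involves noise of scale at most $t$ within distance $t$ of $x$. An \textbf{$(r,y)$-field around $z$} is a field $\phi_r+V$ with $V$ deterministic and $|V|\leq yr^{-a}$ on $D(z,200r)$.

Tile the plane by regular hexagons of diameter $b^\gamma$. A field colors a tile black if it is non-negative at its center, and white otherwise. A black (resp.\ white) path is a path in the union of the closed black (resp.\ white) tiles. The \textbf{interfaces} are the disjoint simple curves separating the two colors. They are both black and white, and paths of opposite colors cannot cross. All circles and quads are taken in general position with respect to the tiling. When four objects are indexed by $i=1,\dots,4$, \textbf{color $i$} means black for odd $i$ and white for even $i$.

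Constants may depend on $s$, $\gamma$ and the parameters of each statement, but not on $b$, $g$, $V$ or the scale. All statements are meant for $b$ small enough.

\section{Separation of interfaces}\label{sec_sep}

\subsection{Crossing estimates}

Our first lemma says that prescribed crossings can be added to a configuration at a bounded cost.

\begin{lm}\label{glue}
Fix $K$ and $y$. Let $2b\leq t\leq\min(r,1)$ and $\phi=\phi_r+V$ with $V$ deterministic. Consider at most $K$ rectangles with sides in $[t,Kt]$, each with a color and a direction, those of opposite colors being more than $3t$ apart. Let $\mathcal N$ be the event that each is crossed in its color and direction. Suppose that
\begin{itemize}
\item $\Phi\geq0$ is a function of the colors, which does not decrease when a tile within $3t$ of a rectangle is given the color of this rectangle;
\item $H$ is an event that does not involve the noise of scale at most $t$ within $2t$ of the rectangles, and on which $|\phi-\phi_t|\leq yt^{-a}$ on the tiles meeting them.
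\end{itemize}
Then $\E[\Phi\one_H\one_{\mathcal N}]\geq c\,\E[\Phi\one_H]$ with $c=c(K,y)>0$.
\end{lm}
\begin{proof}
Condition on all the noise except that of scale at most $t$ within $2t$ of the rectangles. The conditional covariance between a tile meeting a rectangle and any other tile is that of $\phi_t$. It is non-negative and vanishes beyond distance $2t$. By Lemma \ref{fkg}, $\Phi$ and $\one_{\mathcal N}$ are positively correlated. On $H$, the conditional probability of $\mathcal N$ is bounded below by Lemmas \ref{rsw} and \ref{fkg}.
\end{proof}

Next we obtain independence between scales. For a field $\phi$, we say that the scale $t$ is \textbf{$y$-calm} at $x$ if $|\phi-\phi_t|\leq yt^{-a}$ on $D(x,200t)$.

\begin{lm}\label{calm}
For each $\Lambda>0$, the following holds for all large enough $y$. Let $\phi=\phi_r+V$ and $t_j=2^{-j}t_0$, with $2b\leq t_n<t_0\leq r$ and $|V|\leq t_0^{-a}$ on $D(x,200t_0)$.
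\begin{enumerate}
\item With probability at least $1-e^{-\Lambda n}$, at least half of $t_1,\dots,t_n$ are $y$-calm at $x$.
\item Let $B_j$ be an event determined by the restriction of $\phi-\phi_{t_j}$ to $D(x,200t_j)$ and by the noise of scale at most $t_j$ in $A(x;110t_j,200t_j)$. Assume that its conditional probability given this restriction is at most $p$ when $t_j$ is $y$-calm. Then the probability that $B_j$ occurs for every $y$-calm $t_j$ is at most $e^{-\Lambda n}+p^{n/2}$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $Y_j=t_j^a\sup_{D(x,200t_j)}|\phi-\phi_{t_j}|$ and $Z_i=t_i^a\sup_{D(x,200t_i)}|h_{(t_i,t_{i-1}]}|$, with $t_{-1}=r$. Then $Y_j\leq1+\sum_{i=0}^j2^{-a(j-i)}Z_i$. The $Z_i$ are independent, so (L1) gives $\E\exp\sum_jY_j\leq C^n$. The first point follows from Markov's inequality.

The restriction of $\phi-\phi_{t_j}$ only involves noise at points $(w,t)$ with $t>t_j$ and $|w-x|\leq200t_j+t$. If such a point has $t\leq t_i$, then $i<j$ and $|w-x|\leq101t_i$. Hence the $n$ regions of noise in the statement are independent of all these restrictions. They are also pairwise disjoint. The $B_j$ are therefore conditionally independent given the restrictions, which proves the second point.
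\end{proof}

\begin{lm}\label{twoarm}
There is $\theta\in(0,1)$, independent of $y$, such that for any $(r,y)$-field around $z$ with $r\leq1$, any $x\in D(z,190r)$ and any $b\leq u\leq v\leq r$, the probability that an interface crosses $A(x;u,v)$ is at most $C(y)(u/v)^\theta$.
\end{lm}
\begin{proof}
Apply Lemma \ref{calm} with $\Lambda=1$ and $t_0=\min(v/200,y^{-1/a}r)$. Let $B_j$ be the event that an interface crosses $A(x;120t_j,190t_j)$. At a calm scale, Lemma \ref{glue} provides a black circuit in this ring with probability bounded below, independently of $y$. No interface can cross such a circuit.
\end{proof}

\subsection{Regular radii}

Fix a center $z$ and a radius $\rho_0$, and let $S_\rho$ be the circle of radius $\rho$ around $z$. An \textbf{arc to $\rho$} is a piece of interface that joins $S_{\rho_0}$ to $S_\rho$ inside the ring bounded by these circles. When such arcs exist, they cut the ring into \textbf{sectors}. Each sector contains exactly one monochromatic cluster crossing the ring, and this cluster contains the two arcs bounding the sector. We say that $\rho$ is \textbf{$\delta$-regular} if
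\begin{itemize}
\item[(R1)] every arc to $\rho\mp2\delta$, the value closer to $\rho_0$, extends to an arc to $\rho$;
\item[(R2)] no disk of radius $\delta$ centered on $S_\rho$ meets two distinct arcs to $\rho$.
\end{itemize}

\begin{prop}\label{sep}
Let $y,p>0$. For all small enough $\delta$, all $r\in[\sqrt b,1]$ and any $(r,y)$-field around $z$, each of the following events has probability at least $1-p$.
\begin{enumerate}
\item For $\rho_0=20r$, some $\rho\in[25r,35r]$ is $\delta r$-regular.
\item For $\rho_0=180r$, some $\rho\in[165r,175r]$ is $\delta r$-regular.
\end{enumerate}
\end{prop}

We treat the first case. The second is obtained by reversing the order of the radii. Lengths are measured in units of $r$.

Let $N(\rho)$ be the number of arcs to $\rho$, which is non-increasing in $\rho$. Let $\Pi_\rho$ be a set of at most $C/\delta$ equally spaced points of $S_\rho$, such that each point of $S_\rho$ is within $\delta$ of $\Pi_\rho$. We identify an arc with its starting point $x\in S_{20}$. For $w\in\Pi_\rho$, the point $x$ belongs to one black and one white cluster of $A(z;20,\rho)\setminus D(w,2\delta)$. An arc to $\rho$ is \textbf{pinched at $w$} if one of these two clusters does not reach $S_\rho$. Let $N_\delta(\rho)$ be the number of arcs to $\rho$ that are pinched at some $w\in\Pi_\rho$.

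If (R2) fails, some sector is cut in two by a path lying in one of the disks $D(w,2\delta)$, and its bounding arcs are pinched. They are also pinched if the sector meets $S_\rho$ in a set of length less than $\delta$. Thus
\begin{equation}\label{pinch}
N_\delta(\rho)=0\ \Rightarrow\ \text{(R2)},\qquad\qquad N(\rho)\leq N_\delta(\rho)+C/\delta .
\end{equation}
Proposition \ref{sep} rests on the next inequality, where $0/0=0$.

\begin{lm}\label{cut}
There are $\beta>0$ and $C=C(y)$ such that for $\sqrt b\leq\delta\leq1$ and $25\leq\rho'<35$,
\[ \int_{\rho'}^{35}\E\Big[\frac{N_\delta(\rho)}{N(\rho')}\Big]d\rho\leq C\delta^\beta. \]
\end{lm}

\begin{proof}[Proof of Proposition \ref{sep}]
We first show that $N(26)$ is tight. Let $\beta'=\beta/(8\gamma)$ and let $k_0$ be large. Set $k_{i+1}=k_i^{1+\beta'}$ and $u_i=25+2^{-i}$. Counting edges gives $N\leq b^{-2\gamma}$. So if $N(26)\geq k_0$, there is an $i$ such that
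\[ b^{-2\gamma}\geq N(u_i)\geq k_i\qquad\text{and}\qquad N(u_{i+1})<k_{i+1}. \]
Put $\delta_i=k_i^{-1/(4\gamma)}\geq\sqrt b$. On this event, \eqref{pinch} gives $N_{\delta_i}(\rho)\geq k_i/2$ for all $\rho\in[u_{i+1},u_i]$. By Lemma \ref{cut} with $\rho'=u_{i+1}$, its probability is at most
\[ C2^i\,(k_{i+1}/k_i)\,\delta_i^\beta=C2^ik_i^{-\beta'}. \]
The sum over $i$ tends to $0$ as $k_0\to\infty$.

Now choose $k$ with $\prob(N(26)>k)\leq p/2$, and let $\rho$ be uniform in $[27,35]$. When $N(26)\leq k$, the radii violating (R1) have measure at most $2k\delta$. By \eqref{pinch} and Lemma \ref{cut}, the probability that $N(26)\leq k$ and (R2) fails is at most $Ck\delta^\beta$. It remains to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cut}]
The integrand is at most one, so we may assume that $\delta$ is small. Let $\beta=\theta/10$ and $\delta'=\delta^{1-\beta}$. The radii $\rho\leq\rho'+2\delta'$ contribute at most $2\delta'$. Fix a larger $\rho$.

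Call $w\in\Pi_\rho$ \emph{active} if an interface crosses $A(w;\delta',\sqrt{\delta'})$. Let $Z$ be the number of active points, and $Z_w$ the number of those at distance more than $2\sqrt{\delta'}$ from $w$. Set $Z_0=\delta^{-1}\delta'^{\,\theta/4}$. Then $Z\leq Z_w+CZ_0$, and Lemma \ref{twoarm} gives
\begin{equation}\label{active}
\prob(Z>Z_0)\leq C\delta'^{\,\theta/4}.
\end{equation}
By Lemma \ref{calm}, there is a constant $y_0$ such that, except with probability $C\delta^9$, every $w\in\Pi_\rho$ has a $y_0$-calm scale among the numbers $2^{-j}\delta'/200\geq2\delta$. Let $H_{w,t}$ be the event that $t$ is the largest such scale. It only involves noise of scale larger than $t$.

For $x$ a point where $S_{20}$ meets an edge of the tiling, let $E_{x,w}$ be the event that
\begin{itemize}
\item $x$ starts an arc to $\rho'$, and the interface issued from $x$ reaches $D(w,\delta')$ before leaving $A(z;20,\rho)$;
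\item $Z_w\leq Z_0$;
\item the black cluster of $x$ in $A(z;20,\rho)\setminus D(w,2\delta)$ does not reach $S_\rho$.
\end{itemize}
If $Z\leq Z_0$ and the arc $x$ is pinched at $w$, then $E_{x,w}$ or its analogue with the colors exchanged occurs. We treat the first possibility, the other being identical.

The first two conditions and $N(\rho')$ do not depend on the tiles meeting $D(w,195t)$. The third is preserved when these tiles are made white. Let $O_w$ be the event that a white circuit surrounds $D(w,2\delta)$ inside $D(w,\delta')$. We apply Lemma \ref{glue} to rectangles forming a circuit in $A(w;120t,190t)$, and sum over $t$. This gives
\[ \sum_t\E\Big[\frac{\one_{E_{x,w}}\one_{H_{w,t}}}{N(\rho')}\Big]\leq C\,\E\Big[\frac{\one_{E_{x,w}}\one_{O_w}}{N(\rho')}\Big]. \]
Let $R_x$ be the largest distance to $z$ reached by the interface issued from $x$ before it returns to $S_{20}$. On $E_{x,w}\cap O_w$, this interface cannot enter $D(w,2\delta)$. Being a black path, it does not reach $S_\rho$. Hence $R_x\in[\rho-\delta',\rho)$. Moreover $w$ is active and $Z\leq CZ_0$. Summing over $w$ and $x$, and using \eqref{active},
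\[ \E\Big[\frac{N_\delta(\rho)}{N(\rho')}\Big]\leq C\delta'^{\,\theta/4}+CZ_0\,\E\Big[\frac1{N(\rho')}\sum_{x\text{ arc to }\rho'}\one_{\{\rho-\delta'\leq R_x<\rho\}}\Big]. \]
The integral in $\rho$ of the last expectation is at most $\delta'$. We conclude because $Z_0\delta'=\delta^{(1-\beta)\theta/4-\beta}\leq\delta^\beta$.
\end{proof}

\section{The tree of pivotal cells}\label{sec_tree}

We now prove the counterpart of Theorems \ref{main} and \ref{pivthm} for layered fields. Given a coloring, let $F^{\rm cr}$ be the indicator of a black left-right crossing of $Q$. Let $F^{\rm nod}$ be the indicator that there are both a black and a white left-right crossing.

\begin{prop}\label{layered}
Let $Q$ be a quad, $r_0\in(0,1]$ and $K>0$. There is $c>0$ such that the following holds for every $r_*>0$ and $b$ small enough. Let $\phi=\phi_{r_0}+V$, with $V$ deterministic and $|V|\leq K$ within distance $r_0$ of $Q$.
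\begin{enumerate}
\item If $F\in\{F^{\rm cr},F^{\rm nod}\}$ and $G\in[0,1]$ is a function of the noise of scale larger than $r_*$, then $\E[(F-G)^2]\geq c$.
\item With probability at least $c$, some disk of radius at most $r_*$ is joined in $Q$ to the left and right sides by black paths, and to the other two sides by white paths. This disk belongs to a finite list that does not depend on $b$.
\end{enumerate}
\end{prop}

\subsection{Cells}

A \textbf{cell} is a pair $X=(z,r)$ with $2b\leq r\leq1$. Its \textbf{free noise} is the noise of scale at most $r$ with position in $D(z,100r)$. Let $\F_X$ be the $\sigma$-field generated by the rest of the noise.

The $i$-th \emph{corridor} of $X$ is obtained by rotating $[0,\infty)\times[-5r,5r]$ by $(i-1)\pi/2$ and translating by $z$. The $i$-th \textbf{gate} is the part of this corridor between the abscissas $60r$ and $140r$. It has an \emph{inner square}, between $60r$ and $70r$, and an \emph{outer square}, between $130r$ and $140r$. Let $\Gamma_X$ be the event that, for each $i$, paths of color $i$ cross the $i$-th gate along the corridor and its two squares across the corridor. On $\Gamma_X$, a path of color $i$ that crosses one of these squares along the corridor is connected to the crossing of the gate.

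Let $y$ be a constant, fixed below. Let $H_X$ be the event that $r$ is $y$-calm at $z$. Let $2p$ be the constant given by Lemma \ref{glue} for the event $\Gamma_X$, with $t=r$ and this $y$. The cell is \textbf{admissible} on the event
\[ \Adm(X)=H_X\cap\{\prob(\Gamma_X\,|\,\F_X)\geq p\}\in\F_X. \]
Let $E\in\F_X$ be an event of the colors that is monotone near the gates in the sense of Lemma \ref{glue}. Then
\[ 2p\,\prob(E\cap H_X)\leq\prob(E\cap H_X\cap\Gamma_X)\leq\prob(E\cap\Adm(X))+p\,\prob(E\cap H_X), \]
so that
\begin{equation}\label{adm}
\prob(E\cap\Adm(X))\geq p\,\prob(E\cap H_X).
\end{equation}

A \textbf{family} for $X$ is a set of cells $X'=(z',r')$ with a common scale $r'\leq r/1000$, whose centers lie in $D(z,14r)$ and are at least $500r'$ apart. Note that $\F_X\subset\F_{X'}$. Let $\Link(X,X')$ be the event that, for each $i$, there is a path of color $i$ in $A(z;0,80r)\setminus D(z',120r')$ which
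\begin{itemize}
\item crosses the $i$-th inner square of $X$ and the $i$-th outer square of $X'$ along the corridors;
\item stays in the $i$-th corridor of $X$ in $A(z;50r,80r)$, and in that of $X'$ in $A(z';120r',150r')$.
\end{itemize}
This event belongs to $\F_{X'}$, and it is monotone near the gates of both cells. The next proposition says that the tree is supercritical.

\begin{prop}\label{growth}
For $y$ large enough, there is a finite list of families for the cell $(0,1)$ with the following property. For each cell $X=(z,r)$ with $r\geq b^{1/4}$ and each $(r,y)$-field around $z$, one of them, once rescaled by $r$ and translated by $z$, gives a family $\mathcal C$ such that
\[ \sum_{X'\in\mathcal C}\prob\big(\Link(X,X')\cap\Adm(X')\big)\geq2/p. \]
\end{prop}

We postpone its proof to Section \ref{sec_first}.

\subsection{The second moment}

\begin{proof}[Proof of Proposition \ref{layered}]
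\emph{The root.} Fix a cell $X_0=(z,r)$ with $D(z,200r)$ in the interior of $Q$. By (L1), we have $\prob(H_{X_0})\geq1/2$ if $y$ is large and $r$ is small in terms of $K$. Let $E_0$ be the following event.
\begin{itemize}
\item For each $i$, a path of color $i$ in $Q\setminus D(z,120r)$ crosses the $i$-th outer square along the corridor, stays in this corridor in $A(z;120r,150r)$, and reaches a side of $Q$. The black paths reach the left and right sides, and the white ones reach the other two.
\item A white path crosses $Q$ from left to right outside $D(z,150r)$.
\end{itemize}
The event $E_0$ is implied by the crossing of finitely many rectangles of a small fixed size $t$, those of opposite colors being more than $3t$ apart. By (L1), with probability at least $3/4$, the field $\phi-\phi_t$ is bounded near $Q$ by a constant. Lemma \ref{glue} and \eqref{adm} then show that $R=E_0\cap\Adm(X_0)\in\F_{X_0}$ has probability at least some $c_0>0$.

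\emph{One generation.} Let $X=(z,r)$ be admissible. Given $\F_X$, the field on $D(z,90r)$ is an $(r,y)$-field with $V=\phi-\phi_r$. Let $\mathcal C_X$ be the first family of the list that satisfies Proposition \ref{growth} for this $V$. For $X'\in\mathcal C_X$, set
\[ S(X,X')=\Gamma_X\cap\Link(X,X')\cap\Adm(X')\in\F_{X'},\qquad m_X=\sum_{X'\in\mathcal C_X}\prob(S(X,X')\,|\,\F_X). \]
Condition on $\F_X$ and on the noise with position in $D(z,20r)$. This determines $\Adm(X')$ and does not change the conditional probability of $\Gamma_X$. The conditional covariance between a tile of a gate and a tile meeting $D(z,80r)$ is that of $\phi_r$. So by Lemma \ref{fkg}, $\Gamma_X$ and $\Link(X,X')$ are positively correlated. It follows that $m_X\geq p\cdot2/p=2$.

\emph{The weights.} Define $M_X^0=\one_{\Adm(X)}$ and
\[ M_X^k=\frac{\one_{\Adm(X)}}{m_X}\sum_{X'\in\mathcal C_X}\one_{S(X,X')}M^{k-1}_{X'}. \]
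We fix $k$ so that $140\cdot1000^{-k}\leq r_*$. Only finitely many cells can appear in $M^k_{X_0}$, and for small $b$ their scales exceed $b^{1/4}$.

By induction, $\E[M_X^k\,|\,\F_X]=\one_{\Adm(X)}$, and $M_X^k$ only involves noise at points $(w,t)$ with $|w-z|\leq200r+\max(t,b)$. Hence, for distinct $X',X''\in\mathcal C_X$, the variable $M^{k-1}_{X'}$ is $\F_{X''}$-measurable, and
\[ \E[M^{k-1}_{X'}M^{k-1}_{X''}\,|\,\F_X]\leq1. \]
Let $n_0$ bound the size of the families, and let $B_k$ be the smallest constant that bounds $\E[(M^k_X)^2\,|\,\F_X]$ for all the cells involved. We expand the square and drop the events $S$ in the off-diagonal terms. This gives
\[ \E[(M^k_X)^2\,|\,\F_X]\leq m_X^{-2}\big(m_XB_{k-1}+n_0^2\big)\leq B_{k-1}/2+n_0^2/4. \]
So $B_k\leq n_0^2$ for all $k$. The variable $M=\one_RM^k_{X_0}$ therefore satisfies
\begin{equation}\label{moments}
\E[M]\geq c_0,\qquad\E[M^2]\leq n_0^2 .
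\end{equation}

\emph{Conclusion.} Unfolding the recursion, $M=\sum_Xw_X$. Here $X$ runs over the possible cells of generation $k$, and $w_X\geq0$ is $\F_X$-measurable. On $\{w_X>0\}$, the cell $X$ is admissible and $E_0$ occurs. Moreover, the links and gates of the ancestors of $X$ join its four outer squares to the four sides of $Q$, in the right colors. Since $\prob(M>0)\geq c_0^2/n_0^2$, this proves the second point.

Let $X=(z,r)$ be such that $w_X>0$, and condition on $\F_X$. If $\Gamma_X$ occurs and the rectangle $z+[-70r,70r]\times[-5r,5r]$ is crossed lengthwise in black, then $F=1$. If $\Gamma_X$ occurs and the corresponding vertical rectangle is crossed lengthwise in white, then $F=0$. By Lemmas \ref{fkg} and \ref{rsw}, both events have conditional probability bounded below. Thus $\Var(F\,|\,\F_X)\geq c_1>0$ on $\{w_X>0\}$.

Since $r\leq r_*$, the variable $G$ is $\F_X$-measurable. So $\E[(F-G)^2\,|\,\F_X]\geq\Var(F\,|\,\F_X)$. Multiplying by $w_X$, summing over $X$ and using $|F-G|\leq1$,
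\[ c_1\E[M]\leq\E[M(F-G)^2]\leq\E[M^2]^{1/2}\,\E[(F-G)^2]^{1/2}. \]
The first point now follows from \eqref{moments}.
\end{proof}

\subsection{The first moment}\label{sec_first}

It remains to prove Proposition \ref{growth}. We take $z=0$ and measure lengths in units of $r$ and fields in units of $r^{-a}$, so that $\phi=\phi_1+V$ with $|V|\leq y$.

Let $F$ be the indicator of a black left-right crossing of $[-50,50]^2$. For $u>0$, let $\mathcal B_u$ be the set of squares of the grid $u\mathbb Z^2$ whose center lies in $D(0,13)$. For $B\in\mathcal B_u$ with center $z_B$, let $\Piv_B$ be the event that $F$ can be changed by recoloring the tiles meeting $D(z_B,3u)$. On $\Piv_B$, four paths of alternating colors join $D(z_B,4u)$ to $S_{50}$. The proposition will follow from two lemmas. The first counts pivotal squares.

\begin{lm}\label{count}
Let $\eta=\min(a,\theta)/3$. For each $y$, there are $c_y,t_y>0$ such that the following holds for each fixed $t\leq t_y$. Let $\mathcal D$ be an event of probability at least $1-c_y$ that does not involve the noise with position in $D(0,18)$. Then, for at least one $u\in\{t,t^2\}$,
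\[ n(u):=\sum_{B\in\mathcal B_u}\prob(\Piv_B\cap\mathcal D)\geq u^{-\eta}. \]
\end{lm}

The second turns four arms into a link. Given small $\delta_1,\delta_2$ and large $y_1,y_2$, we define two events.
\begin{itemize}
\item $\mathcal D$: the first event of Proposition \ref{sep} holds for $(0,1)$ with $\delta=\delta_1$, and $|h_{(\delta_1^2,1]}|\leq y_1$ on $A(0;20,80)$.
\item $\mathcal D'(X')$, for $X'=(z',r')$: the event $H_{X'}$ holds, the second event of Proposition \ref{sep} holds for $(z',r')$ with $\delta=\delta_2$, and $|h_{(\delta_2^2r',r']}|\leq y_2r'^{-a}$ on $A(z';120r',190r')$.
\end{itemize}

\begin{lm}\label{hook}
There is $c>0$, depending on $y,y_1,y_2,\delta_1,\delta_2$, such that for $B\in\mathcal B_u$ and $X'=(z_B,r')$ with $u\leq r'\leq\delta_1^2/1000$,
\[ \prob\big(\Link(X,X')\cap\Adm(X')\big)\geq c\,\prob\big(\Piv_B\cap\mathcal D\cap\mathcal D'(X')\big). \]
\end{lm}

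\begin{proof}[Proof of Proposition \ref{growth}]
Let $\kappa=\eta/4$. We consider the scales $r'=2^{-j}u^{1-\kappa}\geq u$ with $j\geq1$. There are about $\kappa\log_2(1/u)$ of them. Let $\Lambda=20/\kappa$, and let $y$ be large enough for Lemma \ref{calm} with this $\Lambda$. By Proposition \ref{sep} and (L1), we can choose $\delta_2$ and $y_2$ so that, at a $y$-calm scale, $\mathcal D'$ fails with conditional probability at most $e^{-2\Lambda}$. When $u$ is small, $|V|\leq u^{-a(1-\kappa)}$. Lemma \ref{calm} then shows that, for each $B\in\mathcal B_u$, the event $\mathcal D'(z_B,r')$ holds for one of these scales, except with probability $u^{10}$.

Next choose $\delta_1$ and $y_1$ so that $\prob(\mathcal D)\geq1-c_y$. Let $t$ be small and let $u\in\{t,t^2\}$ be given by Lemma \ref{count}. By Lemma \ref{hook},
\[ \sum_{r'}\sum_{B\in\mathcal B_u}\prob\big(\Link(X,(z_B,r'))\cap\Adm(z_B,r')\big)\geq c\,(u^{-\eta}-Cu^8). \]
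For each $r'$, the cells $(z_B,r')$ can be split into at most $C(r'/u)^2\leq Cu^{-2\kappa}$ families. One of these families contributes at least $cu^{-\eta/2}/\log(1/u)$. This exceeds $2/p$ once $t$ is fixed small enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
For $\rho\in[5,6]$, consider the following independent pieces of noise.
\begin{itemize}
\item The piece $W_0$ is the noise of scale in $(t,1]$ with position in $D(0,10)$.
\item For each $B\in\mathcal B_t$ meeting $D(0,\rho)$, the piece $W_B$ is the noise of scale at most $t$ with position in $B$.
\end{itemize}
Let $\mathcal G_\rho$ be the $\sigma$-field generated by the remaining noise. It contains $\mathcal D$.

\emph{The conditional variance.} Resample all the pieces. Consider the event that $[-50,50]\times[-1,1]$ is crossed lengthwise in black before resampling, and the event that $[-1,1]\times[-50,50]$ is crossed lengthwise in white afterwards. They are independent, because all the noise that affects both rectangles has been resampled. By Lemma \ref{rsw}, $\E[\Var(F|\mathcal G_\rho)]\geq2c_y$ for some $c_y>0$. Hence $\E[\Var(F|\mathcal G_\rho)\one_{\mathcal D}]\geq c_y$.

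\emph{An algorithm.} Given $\mathcal G_\rho$, reveal $W_0$ and the pieces $W_B$ within $5t$ of $S_\rho$. This determines the color of each tile that is not contained in $D(0,\rho-3t)$. Then follow each interface entering this disk until it leaves, revealing pieces as needed. The interfaces not explored are loops inside the disk, so $F$ is now known.

Suppose $z_B$ is at distance $d\geq20t$ from $S_\rho$. Then $W_B$ is revealed only if an interface crosses $A(z_B;3t,d/2)$. This event is independent of $\mathcal G_\rho$, and has probability at most $C(t/d)^\theta$ by Lemma \ref{twoarm}. The average over $\rho$ of the resulting bound is at most $Ct^\theta$. Resampling $W_B$ can change $F$ only on $\Piv_B$. We apply Lemma \ref{osss} given $\mathcal G_\rho$, integrate on $\mathcal D$ and average over $\rho$. This yields
\begin{equation}\label{os}
c_y\leq\E\big[|F-F^0|\one_{\mathcal D}\big]+Ct^\theta n(t),
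\end{equation}
where $F^0$ is the value of $F$ after resampling $W_0$.

\emph{The influence of $W_0$.} Let $\zeta$ be the field generated by $W_0$, and $\zeta'$ an independent copy. It is supported in $D(0,11)$ and has variance at most $Ct^{-2a}$. Let $u=t^2$. For $B\in\mathcal B_u$, let $Z_B$ be the standard gaussian proportional to $W(B\times(u/2,u])$. The functions $\varphi_B(v)=\E[Z_B\phi(v)]$ are non-negative, and their sum is at least $cu^{-a}$ on $D(0,11)$.

Suppose for a moment that $F$ is a smooth increasing function of the values $\phi(v)$ at the centers of the tiles. Replace $\zeta$ by $\zeta\cos\vartheta+\zeta'\sin\vartheta$, for $0\leq\vartheta\leq\pi/2$. This field has the law of $\zeta$ and is independent of its derivative in $\vartheta$. Hence
\begin{align*}
\E\big[|F-F^0|\one_{\mathcal D}\big]&\leq\frac\pi2\,\E\Big[\Big|\sum_v\partial_vF\,\zeta'(v)\Big|\one_{\mathcal D}\Big]\leq Ct^{-a}\sum_{v\in D(0,11)}\E[\partial_vF\,\one_{\mathcal D}]\\
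&\leq Ct^{-a}u^a\sum_{B\in\mathcal B_u}\sum_v\varphi_B(v)\,\E[\partial_vF\,\one_{\mathcal D}]=Ct^a\sum_{B\in\mathcal B_u}\E[Z_BF\one_{\mathcal D}].
\end{align*}
The last step is gaussian integration by parts. By dominated convergence, the inequality between the first and last terms also holds for our indicator $F$.

Let $F_B$ be the value of $F$ when the tiles meeting $D(z_B,3u)$ are made white. The pair $(F_B,\one_{\mathcal D})$ is independent of $Z_B$, so
\[ \E[Z_BF\one_{\mathcal D}]=\E[Z_B(F-F_B)\one_{\mathcal D}]\leq\log(1/u)\,\prob(\Piv_B\cap\mathcal D)+u^{10}. \]
With \eqref{os}, we obtain
\[ c_y\leq Ct^a\log(1/t)\,n(t^2)+Ct^\theta n(t)+Ct. \]
For small $t$, this is impossible if both $n(t)<t^{-\eta}$ and $n(t^2)<t^{-2\eta}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hook}]
We first describe a way of drawing a path along a given curve $T$. Let $\widetilde T$ be the union of the squares of $t\mathbb Z^2$ meeting $T$. Each of these squares is framed by four rectangles of size $3t\times t$. We say that $\widetilde T$ \textbf{carries a net} of a given color if all these rectangles are crossed lengthwise in this color. The crossings then form a connected set, which lies within $3t$ of $T$ and contains a circuit around each square. We use the mesh $t=\delta_1^2$ near $X$ and the mesh $t'=\delta_2^2r'$ near $X'$.

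Assume $\Piv_B\cap\mathcal D\cap\mathcal D'(X')$. Let $\rho$ and $\rho'$ be regular radii around $0$ and $z_B$. The four arms contain four paths from $\partial D(z_B,\rho'+2\delta_2r')$ to $S_{\rho-2\delta_1}$, lying between these circles. Label them counterclockwise so that the $i$-th has color $i$.

These paths end in four distinct sectors of $A(0;20,\rho-2\delta_1)$. For each of these sectors, take its first bounding arc in the counterclockwise order. The $i$-th path can be continued in its own color, inside the ring, until it meets this arc. By (R1), it can then follow the arc up to a point $x_i\in S_\rho$. By (R2), the extended path avoids $D(x_j,\delta_1)$ for $j\neq i$. In the same way we continue it inwards, up to a point $x'_i\in\partial D(z_B,\rho')$.

Let $T_i$ be a curve that goes radially from $x_i$ to $S_{40}$, turns to reach the axis of the $i$-th corridor on $S_{45}$, and follows this axis up to $S_{75}$. The $x_i$ are in cyclic order and $\delta_1$ apart. So by interpolating the angles linearly, we can keep the $T_i$ at mutual distance at least $c\delta_1\geq100t$. Define similarly $T_i'$, going radially from $x'_i$ to the radius $160r'$ around $z_B$, reaching the axis of the $i$-th corridor of $X'$ at radius $155r'$, and following it down to $125r'$.

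The \emph{type} $\tau=(\widetilde T_i,\widetilde T'_i)_{i\leq4}$ takes a bounded number of values, up to the position of the grid. We have shown that, for some $\tau$, the following event $E_\tau$ occurs. For each $i$, a path of color $i$ in $A(0;0,35)\setminus D(z_B,165r')$ joins $\widetilde T_i'$ to $\widetilde T_i$, and for $j\neq i$ it stays at distance more than $10t$ from $\widetilde T_j$ and more than $10t'$ from $\widetilde T_j'$.

Let $H$ be the intersection of $H_{X'}$ with the two bounds on $h$ that appear in $\mathcal D$ and $\mathcal D'(X')$. For some deterministic $\tau$,
\[ \prob(E_\tau\cap H)\geq c\,\prob\big(\Piv_B\cap\mathcal D\cap\mathcal D'(X')\big). \]
Near $\widetilde T_i$ and $\widetilde T_i'$, the event $E_\tau$ is monotone in the direction of color $i$. The event $H$ involves neither the noise of scale at most $t'$ near the $\widetilde T'_i$, nor the noise of scale at most $t$ near the $\widetilde T_i$. We may thus apply Lemma \ref{glue} twice, first at scale $t'$ and then at scale $t$. At the cost of a constant factor, this adds a net of color $i$ on each $\widetilde T'_i$ and on each $\widetilde T_i$. Together with $E_\tau$, these nets imply $\Link(X,X')$. Hence
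\[ \prob(\Link(X,X')\cap H_{X'})\geq c\,\prob(E_\tau\cap H), \]
and \eqref{adm} finishes the proof.
\end{proof}

\section{The covariance function}\label{sec_cov}

Here we replace $f_\eps$ by a layered field built from the same noise.

\begin{prop}\label{approx}
Assume (A) or (B). There are $\kappa>0$ and $\gamma\geq4$ such that, for small $\eps$ and $b=\eps^{\kappa/2}$, there is a microscopic field $g$ with $\Var(f_\eps(x)-\phi_\infty(x))\leq Cb^2$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pivthm}]
Increasing $\gamma$ if needed, Proposition \ref{approx} and a union bound over the tiles show the following. With probability tending to one, $|f_\eps(x)-\phi_\infty(v)|\leq\sqrt b$ whenever $x$ is near $Q$ and $v$ is the center of its tile.

On this event, $\Cross_\eps$ lies between the black crossing events of the fields $\phi_\infty-\ell\mp\sqrt b$. By (L2) with $t=1$, the probabilities of these two nested events differ by $O(\sqrt b)$. Hence $\one_{\Cross_\eps}$ agrees, with probability tending to one, with the indicator $F^{\rm cr}$ for $\phi_\infty-\ell$. The same argument applies to any connection event of either color. Now $\Nod_\eps$ holds if $\{f_\eps>\ell\}$ and $\{f_\eps<\ell\}$ both cross $Q$, and it implies that $\{f_\eps\geq\ell\}$ and $\{f_\eps\leq\ell\}$ both do. So $\one_{\Nod_\eps}$ agrees with $F^{\rm nod}$ in the same sense.

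Condition on the noise of scale larger than $1$. Then $\phi_\infty-\ell=\phi_1+V$, and for a suitable $K$ we have $|V|\leq K$ within distance $1$ of $Q$ with probability at least $1/2$. Theorem \ref{pivthm} follows from the second point of Proposition \ref{layered}.

For Theorem \ref{main}, let $G$ be the conditional probability of $A$ given the noise of scale larger than $r_*$. By the first point of Proposition \ref{layered}, there is $c>0$, independent of $A$ and $r_*$, such that
\[ \liminf_{\eps\to0}\prob(A\,\triangle\,\Cross_\eps)^{1/2}\geq c-\|G-\one_A\|_2, \]
and similarly for $\Nod_\eps$. By martingale convergence, the last term tends to $0$ with $r_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Take $\kappa=1/10$ in case (A) and $\kappa=\min(1/10,s-1/2)$ in case (B). Let $u=\eps^\kappa=b^2$. Let $\chi\geq0$ be smooth, radial, supported in the unit disk and equal to $1$ near $0$. Set
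\[ m'=m_\eps\,\chi(\cdot/u),\qquad g=m'*h_{(0,u]}+h_{(u,b]}. \]
The kernels of $g$ are radial and supported in $D(0,b)$. The spectral moments of $g$ and $f_\eps$ are bounded by powers of $1/\eps$. By the Sobolev inequality, the required gradient bound holds for both when $\gamma$ is large.

We have $f_\eps-\phi_\infty=(m_\eps-m')*h_{(0,u]}+(m_\eps*h_{(u,\infty)}-h_{(u,\infty)})$, and $\hat m_\eps$ and $\hat m'$ are bounded. So the variance of this difference, and also the uniform distance between the covariances of $f_\eps$ and $\phi_\infty$, are at most $C\Delta$, where
\begin{equation}\label{delta}
\Delta=\int|\hat m_\eps-\hat m'|\,\varrho_{(0,u]}\,d\xi+\int|\hat m_\eps-1|\,\varrho_{(u,\infty)}\,d\xi .
\end{equation}
Since $|\hat m_\eps-1|\leq C\eps|\xi|$ and $\varrho_{(u,\infty)}\leq C|\xi|^{-2s}(1+u|\xi|)^{-4}$, the second integral is at most $C\eps u^{-3}\leq Cu$. For the first one we use $\varrho_{(0,u]}\leq|\xi|^{-2s}$.

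In case (A), the rapid decay of $m$ gives $|\hat m_\eps-\hat m'|\leq C\eps(1+|\xi|)^{-2}$. In case (B), $\hat m'$ is the convolution of the indicator of $D(0,1/\eps)$ with a Schwartz kernel of width $1/u$ and integral one. So for every $N$,
\[ |\hat m_\eps-\hat m'|\leq C_N\big(1+u\,\big||\xi|-1/\eps\big|\big)^{-N}, \]
and the first integral is at most $C\eps^{2s-1}/u\leq Cu$. In both cases $\Delta\leq Cu=Cb^2$.

It remains to check that the covariance $K_g$ of $g$ is non-negative. In case (A) its kernels are non-negative. In case (B), for $|x|>4u$, $K_g(x)$ equals the covariance of $h_{(u,b]}$, which is non-negative. For $|x|\leq4u$,
\[ K_g(x)\geq K_{f_\eps}(x)-Cu-Cb^{-2a},\qquad K_{f_\eps}(x)=\frac{|x|^{-2a}}{2\pi}\int_0^{|x|/\eps}v^{2a-1}J_0(v)\,dv . \]
The successive arches of the Bessel function $J_0$ have decreasing areas \cite{cooke}, so $I(v)=\int_0^vJ_0$ is positive. Also $I(v)\geq v/2$ for $v\leq1$. Since $2a<1$,
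\[ \int_0^Yv^{2a-1}J_0(v)\,dv=Y^{2a-1}I(Y)+(1-2a)\int_0^Yv^{2a-2}I(v)\,dv\geq c\min(Y,1)^{2a}. \]
Hence $K_{f_\eps}(x)\geq cu^{-2a}=cb^{-4a}$ for $|x|\leq4u$, and $K_g(x)>0$ for small $\eps$.
\end{proof}

\section{The case of a flat torus}\label{sec_torus}

\begin{proof}[Proof of Theorem \ref{torus}]
Choose $r_0\leq1$ so that the $10r_0$-neighborhood of $Q$ is isometric to a subset of the plane. Let $W$ now be a white noise on $\Sigma\times(0,\infty)$. Define $h_I$ as before, except that the spatial mean is removed from the layers of scale larger than $r_0$. The coefficient of $h_{(0,\infty)}$ on $\psi_n$ has variance $\lambda_n^{-s}$ when $\lambda_n>0$, and these coefficients are independent. So we may assume that, with $\eps=L^{-1/2}$ and $m$ as in (B),
\[ m_\eps*h_{(0,\infty)}=f_L+Z, \]
where $Z$ is a gaussian constant independent of $(\xi_n)$.

Define $g$ as in Section \ref{sec_cov}. Near $Q$, the field $\phi_{r_0}$ has the same law as in the plane, and $h_{(r_0,\infty)}$ is smooth and independent of it. The integrals in \eqref{delta} become sums over the dual lattice. They obey the same bounds, because our majorants vary by a bounded factor over unit distances away from the origin, and the zero frequency contributes at most $C\eps$. The proof of Theorem \ref{main} therefore applies to $f_L+Z$, with $r_0$ in place of $1$. It gives a constant $c>0$ that works for all events of $W$.

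To remove $Z$, let $\varphi$ be a smooth function with zero mean that equals $1$ near $Q$. Its projections $\varphi_L$ on the eigenvalues at most $L$ converge to $\varphi$ uniformly. Write $\mathcal E(f)$ for either crossing event of a field $f$. Suppose that $\prob(A\,\triangle\,\mathcal E(f_L))\leq p$ along a subsequence. Let $A^z$ be the event that the coefficients of $\sum\xi_n\lambda_n^{-s/2}\psi_n+z\varphi$ belong to $A$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[ \prob\big(A^z\,\triangle\,\mathcal E(f_L+z\varphi_L)\big)\leq e^{Cz^2}\sqrt p. \]
Since $Z\varphi_L-Z\to0$ uniformly on $Q$, the comparison of levels in Section \ref{sec_cov} shows that $\mathcal E(f_L+Z\varphi_L)$ and $\mathcal E(f_L+Z)$ differ with vanishing probability. Applying the result for $f_L+Z$ to the event $A^Z$, we get, for every $K$,
\[ c\leq\prob(|Z|>K)+e^{CK^2}\sqrt p. \]
For $K$ large, this bounds $p$ from below independently of $A$.
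\end{proof}

\section{Appendix}

\subsection{Positive association}

We use a local form of Pitt's theorem \cite{pitt}. Variants of it are common in gaussian percolation, see for instance \cite{drrv}.

\begin{lm}\label{fkg}
Let $(\phi(v))$ be a finite gaussian vector with covariance $K$, and let $\Phi_1,\Phi_2$ be functions of its signs. Suppose that whenever $\Phi_1$ depends on $v$, $\Phi_2$ depends on $v'$ and $K(v,v')\neq0$, we have $K(v,v')>0$, and $\Phi_1$ in $v$ and $\Phi_2$ in $v'$ are both increasing or both decreasing. Then $\mathrm{Cov}(\Phi_1,\Phi_2)\geq0$.
\end{lm}
\begin{proof}
Extend $\Phi_1$ and $\Phi_2$ multilinearly, and replace $\one_{[0,\infty)}$ by smooth increasing approximations. This preserves the hypotheses. For smooth functions,
\[ \mathrm{Cov}(\Phi_1,\Phi_2)=\int_0^1\sum_{v,v'}K(v,v')\,\E\big[\partial_v\Phi_1(\phi)\,\partial_{v'}\Phi_2(\phi^u)\big]du, \]
where $\phi^u$ is a copy of $\phi$ with correlation $u$. Each term is non-negative.
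\end{proof}

\subsection{Box crossing}

K\"ohler-Schindler and Tassion \cite[Theorem 1]{kt} proved the following. For each $\rho\geq1$ there is a homeomorphism $\Psi_\rho$ of $[0,1]$ such that, for every positively associated bond percolation on $\mathbb Z^2$ invariant under the symmetries of the lattice, and for every $n$, the probability of crossing $[-\rho n,\rho n]\times[-n,n]$ in the long direction is at least $\Psi_\rho$ of the probability of crossing it in the short direction.

\begin{lm}\label{rsw}
For all $K,y$ there is $c>0$ such that, for $2b\leq t\leq1$, any rectangle with sides in $[t,Kt]$ is crossed in a given direction by a black path of $\phi_t-yt^{-a}$ with probability at least $c$. The same holds for white paths of $\phi_t+yt^{-a}$.
\end{lm}
\begin{proof}
By symmetry and duality, $\{\phi_t\geq0\}$ crosses any square with probability at least $1/2$. Take a very fine square grid parallel to the rectangle, and open an edge if $\phi_t\geq-t^{-a}/2$ along it. This percolation is invariant, and it is positively associated by \cite{pitt}. By continuity of $\phi_t$, it crosses a square of side $t$ with probability at least $1/3$. By the theorem above, $\{\phi_t\geq-t^{-a}/2\}$ crosses our rectangle with probability bounded below.

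With probability tending to one as $b\to0$, the oscillation of $\phi_t$ on each tile meeting the rectangle is less than $1/2$. The tiles along the crossing are then black for $\phi_t+t^{-a}$. We pass to $\phi_t-yt^{-a}$ by (L2) and the Cauchy--Schwarz inequality. The white case follows by symmetry.
\end{proof}

\subsection{The OSSS inequality}

The last tool is due to O'Donnell, Saks, Schramm and Servedio \cite{osss}. Their proof applies to arbitrary product spaces, and \cite{mui} uses it in this form.

\begin{lm}\label{osss}
Let $F\in\{0,1\}$ be a function of finitely many independent variables. Consider an algorithm that determines $F$ by revealing them one at a time, and reveals the $i$-th with probability $\delta_i$. Let $F^i$ be the value of $F$ after resampling the $i$-th variable. Then
\[ \Var(F)\leq\sum_i\delta_i\,\prob(F\neq F^i). \]
\end{lm}

\end{document}
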